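\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{\bf Yang--Mills connections of charge one on flat four-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
A flat four-torus carries no $\SU(2)$ instanton of charge one. For harmonic maps of degree one from a two-torus to the sphere, the analogous obstruction extends to the second order equation, by a theorem of Eells and Wood. We show that this is not so in gauge theory. If the successive minima of the lattice satisfy $\ell_4\ge C_0\ell_2$, where $C_0$ is an absolute constant, then the bundles of charge $\pm1$ carry irreducible Yang--Mills connections, which are necessarily non-minimal. For an arbitrary flat torus we obtain an alternative: either there is a solution of charge one, or the trivial bundle has an irreducible solution whose self-dual curvature vanishes at fourteen or more of the sixteen half-periods.

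\section{Introduction and main results}

Let $T=\R^4/\Lambda$ be an oriented flat torus and let $E\to T$ be an $\SU(2)$-bundle of charge $k=c_2(E)[T]$. The Yang--Mills problem on $E$ asks for a smooth connection $A$ whose curvature satisfies
$$
(\mathcal{Y}_k)\qquad\qquad d_A^*F_A=0\quad\mbox{on } T .
$$
Instantons, that is, connections with $F_A^+=0$ or $F_A^-=0$, are particular solutions.

Gauge fields on the torus have been studied since the work of 't~Hooft \cite{tH} and van Baal \cite{vB}; see the survey \cite{GA}. Instantons exist when $|k|$ is large, by Taubes \cite{T2}. The charge $k=\pm1$ is exceptional. By means of the Nahm transform, Braam and van Baal \cite{BvB} (see also Schenk \cite{Sche}) proved that \emph{no flat four-torus carries an $\SU(2)$ instanton of charge $\pm1$}. Numerically, a field of charge one shrinks to a point as its energy is lowered \cite{GGSB}. There are no reducible solutions of odd charge either, because the intersection form of $T$ is even.

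This leaves the question whether $(\mathcal{Y}_{\pm1})$ has any solution. To our knowledge, it has not been decided for a single flat torus. The two-dimensional analogy suggests a negative answer: a two-torus has no holomorphic map of degree one to the sphere, and Eells and Wood \cite{EW} showed that it has no harmonic map of degree one either.

On other manifolds, solutions which are not instantons were found by Sibner--Sibner--Uhlenbeck \cite{SSU}, Sadun--Segert \cite{SS}, Bor \cite{Bor}, Parker \cite{Par} and Wang \cite{Wang}. These works use rotational symmetries of $\mathbb{S}^4$, $\mathbb{CP}^2$, $\mathbb{S}^1\times\mathbb{S}^3$ or $\mathbb{S}^2\times\mathbb{S}^2$, which a torus does not have. For recent obstructions to gluing instantons to anti-instantons, see Waldron--Yin \cite{WY}.

Solutions of $(\mathcal{Y}_k)$ are the critical points of
\begin{equation}\label{func}
\YM(A):=\frac1{8\pi^2}\int_T|F_A|^2=k+\frac1{4\pi^2}\|F_A^+\|_{2}^2=-k+\frac1{4\pi^2}\|F_A^-\|_{2}^2 .
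\end{equation}
Here $|X|^2=\mathrm{tr}(X^*X)$ for matrices, and the forms $dx_i\wedge dx_j$, $i<j$, are orthonormal. For $k=1$ the infimum of $\YM$ is $1$ and is not attained. There is not even a local minimum. Indeed, by Bourguignon--Lawson \cite{BL}, a weakly stable $\SU(2)$ solution on a compact oriented homogeneous four-manifold is an instanton or is abelian.

Compactness is lost through the following \emph{bubbles}. Let $e_1,e_2,e_3\in\su(2)$ satisfy the quaternion relations. On $\R^4$, with coordinates $z_0,\dots,z_3$, put
$$
\omega_a:=dz_0\wedge dz_a+dz_b\wedge dz_c\quad\mbox{for $(a,b,c)$ cyclic},\qquad \Omega:=\sum_{a=1}^3\omega_a\otimes e_a .
$$
The anti-self-dual instanton of scale $\delta>0$ is, in the singular gauge,
\begin{equation}\label{bubble}
I_\delta:=-\frac{\delta^2}{|z|^2(\delta^2+|z|^2)}\;\iota_z\Omega .
\end{equation}

Let $\ell_1\le\ell_2\le\ell_3\le\ell_4$ be the successive minima of $\Lambda$, let $\Lambda^*$ be the dual lattice, and set
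\begin{equation}\label{gamma}
\gamma(T):=\Vol(T)\,\min\big\{|\xi\wedge\eta|^2:\ \xi,\eta\in\Lambda^*\mbox{ linearly independent}\big\}.
\end{equation}
Rankin \cite{Ran} proved that $\gamma(T)\le 3/2$ for every lattice. One also has $\gamma(T)\le C\ell_1\ell_2/(\ell_3\ell_4)$. Our main result is the following.

\begin{thm}\label{th:main}
There is an absolute constant $C_0$ such that, if $\ell_4\ge C_0\,\ell_2$, then each of the problems $(\mathcal{Y}_1)$ and $(\mathcal{Y}_{-1})$ has a smooth solution $A$. This solution is irreducible, is not an instanton, and satisfies
$$
1<\YM(A)<1+\gamma(T).
$$
\end{thm}

Thus the Eells--Wood theorem has no counterpart for Yang--Mills fields. The hypothesis involves no symmetry of the lattice and no condition on $\ell_1$. It holds for $Y\times(\R/L\Z)$, where $Y$ is any flat three-torus and $L$ is large. It also holds for the product of any flat two-torus with a sufficiently small one. Moreover, the energy of our solutions tends to the topological bound $1$ as $\ell_4/\ell_2\to\infty$. Hence there is no energy gap above this bound which is uniform over flat tori.

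We now describe the proof. We work with connections that are invariant under $x\mapsto-x$. Such a connection carries a sign at each of the sixteen fixed points, and most patterns of signs are incompatible with flatness. Among the solutions of charge zero with such a pattern we take one of least energy, and we attach a bubble to it at a fixed point $p$. This changes one sign and raises the charge to one. Under the Yang--Mills flow, the new connection can lose its charge only by bubbling off from a non-flat residual solution of the same kind. Minimality excludes this, provided that attaching the bubble costs strictly less than one unit of energy. That is the case if $F^+(p)\ne0$.

The main difficulty is that the least energy solution is not explicit and may be degenerate, while $p$ must be chosen in a finite set. Unique continuation therefore says nothing about $F^+(p)$. We prove that $F^+(p)\neq0$ on elongated tori by studying the holonomy along short closed geodesics.

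Several ingredients come from earlier work. The energy gain from attaching an instanton is due to Taubes \cite{T1} and parallels the work of Brezis--Coron \cite{BC} on harmonic maps; see also \cite{IM,MR}. Its use together with an equivariant variational scheme goes back to \cite{SSU,Par}, and Yin \cite{Yin} uses energy-decreasing gluing for direct minimization on $\mathrm{SO}(3)$-bundles. Signs at fixed points as an obstruction to flatness appear, in dimension two, in \cite{Orb}.

\medskip
We do not know whether $(\mathcal{Y}_1)$ is solvable on \emph{every} flat torus. In particular, Theorem \ref{th:main} does not cover $\R^4/\Z^4$. For an arbitrary lattice we prove the following alternative, where $\cP:=\frac12\Lambda/\Lambda$ is the set of half-periods.

\begin{thm}\label{th:alt}
On every oriented flat four-torus, at least one of the following holds.
\begin{enumerate}
\item[i)] $(\mathcal{Y}_1)$ has an irreducible solution with $1<\YM(A)<1+\gamma(T)$.
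\item[ii)] $(\mathcal{Y}_0)$ has an irreducible solution with $0<\YM(A)\le\gamma(T)$, invariant under $x\mapsto-x$, such that $F_A^+$ vanishes at fourteen or more points of $\cP$.
\end{enumerate}
\end{thm}

In Section 2 we introduce invariant connections and describe how they lose compactness. Section 3 contains the expansion of the functional near a bubble attached to a solution. Section 4 studies solutions of low energy on elongated tori, and Section 5 proves both theorems. The appendix contains some elementary estimates.

\section{Invariant connections and loss of compactness}

Let $\sigma(x)=-x$. Its fixed point set in $T$ is $\cP$, a vector space of dimension four over $\Z_2$. An \emph{invariant connection} is a smooth connection $A$ on an $\SU(2)$-bundle $E$, together with a lift $\tilde\sigma$ of $\sigma$ to $E$ which preserves $A$ and satisfies $\tilde\sigma^2=1$.

At $p\in\cP$ the lift is an element of $\SU(2)$ with square $1$. So it equals $(-1)^{\e(p)}$ for some $\e(p)\in\Z_2$. We set
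$$
S(A):=\{p\in\cP:\ \e(p)=1\}.
$$
In the radial gauge centered at $p$, the lift is $(z,s)\mapsto(-z,(-1)^{\e(p)}s)$.

We call a subset of $\cP$ \emph{affine} if its indicator function $\cP\to\Z_2$ is affine. A non-zero affine function takes the value $1$ at eight or sixteen points. Hence
\begin{equation}\label{dist8}
\#(S\sd S')\ge8\qquad\mbox{for distinct affine sets } S,S',
\end{equation}
where $\sd$ denotes the symmetric difference.

For $v\in\Lambda$, let $H_v(x)\in\SU(E_x)$ be the holonomy along the loop $s\mapsto x+sv$, $0\le s\le1$.

\begin{lem}\label{l:signs}
Let $A$ be an invariant connection of charge $k$. Then:
\begin{enumerate}
\item[i)] $k\equiv\#S(A)\pmod 2$.
\item[ii)] $H_v(p)=(-1)^{\e(p)+\e(p+v/2)}$ for all $p\in\cP$ and $v\in\Lambda$.
\item[iii)] If $A$ is flat, then $S(A)$ is affine.
\end{enumerate}
\end{lem}

\begin{proof}
We construct an equivariant section of $E$, using the radial gauges near $\cP$. Near $p\notin S(A)$ we take a non-zero constant. Near $p\in S(A)$ we take a real linear isomorphism $\R^4\to\mathbb{C}^2$. Since $\sigma$ acts freely on $T\setminus\cP$, these extend to an equivariant section transverse to zero. Its zeros outside $\cP$ come in pairs, and the algebraic number of all its zeros is $k$. This proves i).

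Let $P$ be the parallel transport along the first half of the loop $p+sv$. The map $\sigma$ sends the first half to the second half, traversed backwards. So the transport along the second half is
$$
(\tilde\sigma P\tilde\sigma^{-1})^{-1}=(-1)^{\e(p)+\e(p+v/2)}P^{-1}.
$$
This proves ii). If $A$ is flat, then $v\mapsto H_v(0)$ is a homomorphism, and iii) follows from ii).
\end{proof}

Define
$$
\cS:=\{A:\ A\mbox{ is an invariant solution of }(\mathcal{Y}_0)\mbox{ and } S(A)\mbox{ is not affine}\}.
$$
By Lemma \ref{l:signs}, no element of $\cS$ is flat.

\begin{lem}\label{l:abelian}
The set $\cS$ contains a connection of energy $\gamma(T)$.
\end{lem}

\begin{proof}
Consider the line bundle on $\R^2/\Z^2$ whose sections are the functions on $\R^2$ satisfying
$$
s(y+m)=(-1)^{m_1m_2}e^{-\pi i(m_1y_2-m_2y_1)}s(y),\qquad m\in\Z^2 .
$$
It carries the connection $d+\pi i(y_1dy_2-y_2dy_1)$, of curvature $2\pi i\,dy_1\wedge dy_2$. The involution $s\mapsto s(-\,\cdot)$ preserves this connection. It acts on the fibre at $m/2$ by $(-1)^{m_1m_2}$.

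Let $\xi,\eta$ realize the minimum in \eqref{gamma}. By minimality they are part of a basis of $\Lambda^*$. Hence $(\xi,\eta):T\to\R^2/\Z^2$ maps $\cP$ onto the four half-periods. Let $\mathcal L$ be the pull-back of the above line bundle, and let $A$ be the induced connection on $\mathcal L\oplus\mathcal L^{-1}$.

The curvature of $A$ is parallel, so $A$ is a solution. Its charge is $-c_1(\mathcal L)^2=0$, and $|F_A|^2=8\pi^2|\xi\wedge\eta|^2$. Finally, $S(A)$ has four elements, so it is not affine.
\end{proof}

We use the following known results.

\medskip
\noindent{\bf (R1) Small energy estimate} (Uhlenbeck \cite{Uh}). There are $\e_0,C>0$ such that every Yang--Mills connection on a ball $B_r(x)\subset\R^4$ with $\int_{B_r(x)}|F|^2\le\e_0$ satisfies
$$
r^2|F(x)|+r^3|\nabla F(x)|\le C\Big(\int_{B_r(x)}|F|^2\Big)^{1/2}.
$$

\noindent{\bf (R2) Gap on the sphere} (Gursky--Kelleher--Streets \cite[Corollary 1.2]{GKS}, in the normalization \eqref{func}). An $\SU(2)$ Yang--Mills connection of charge $k$ on the round $\mathbb{S}^4$ is an instanton or has energy at least $|k|+2$. In particular, a non-flat one has energy at least $1$, and at least $2$ if $k=0$.

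\medskip
\noindent{\bf (R3) The flow} (Waldron \cite[Theorem 1.1]{W2}). On a closed four-manifold, a smooth solution of $\partial_tA=-d_A^*F_A$ on a bounded time interval has a smooth limit at the end of that interval. So every smooth connection is the initial value of a global smooth solution. The energy does not increase along it.

\medskip
\noindent{\bf (R4) Bubbling} (\cite{Uh} and \cite[Chapter 4]{DK}; for the flow, \cite{St,Schl,W1}). Let $(A_j)$ be a sequence of Yang--Mills connections of bounded energy on $E\to T$, or let $A_j=A(t_j)$ for a global smooth solution of the flow and suitable times $t_j\to\infty$. Then, along a subsequence:
\begin{itemize}
\item the energy concentrates on a finite set $Z$;
\item up to bundle isomorphisms over $T\setminus Z$, the $A_j$ converge in $C^\infty_{loc}(T\setminus Z)$ to a smooth Yang--Mills connection $A_\infty$ on a bundle $E_\infty\to T$;
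\item at each point of $Z$, suitable rescalings of the $A_j$ converge, in the same sense, to a non-flat Yang--Mills connection on $\mathbb{S}^4$.
\end{itemize}

By (R2) and Fatou's lemma, the limit in (R4) satisfies
\begin{equation}\label{fatou}
\YM(A_\infty)+\#Z\le\liminf\YM(A_j),\qquad \|F_{A_\infty}^\pm\|_2\le\liminf\|F^\pm_{A_j}\|_2 .
\end{equation}
The second inequality also holds for each rescaled limit in place of $A_\infty$.

Both (R3) and (R4) are compatible with the involution. The short time solution of the flow is obtained from a strictly parabolic system and a pointwise ordinary differential equation; see \cite[Section 1]{W1}. Both are uniquely solvable. Both are equivariant if the invariant initial connection is used as the reference connection. Hence an invariant initial value has an invariant global solution.

Now suppose that the $A_j$ in (R4) are invariant. Then $\sigma(Z)=Z$. Transport the lifts $\tilde\sigma_j$ to $E_\infty$. They preserve connections which converge smoothly, so a subsequence of them converges on $T\setminus Z$. The limit has square $1$ and is a parallel section of $\mathrm{Hom}(E_\infty,\sigma^*E_\infty)$. Being parallel, it extends smoothly across $Z$. Thus $A_\infty$ is invariant, and
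\begin{equation}\label{signslimit}
S(A_\infty)\sd S(A_j)\subset Z\qquad\mbox{for large } j .
\end{equation}

\begin{pro}\label{p:least}
The infimum of $\YM$ on $\cS$ is attained, and it is at most $\gamma(T)$.
\end{pro}

\begin{proof}
By Lemma \ref{l:abelian} there is a minimizing sequence with $\YM(A_j)\le\gamma(T)\le3/2$. By \eqref{func}, $\|F_{A_j}^\pm\|_2^2\le6\pi^2$. A rescaled limit would therefore have charge zero and energy at most $3/2$, which (R2) excludes. Hence $Z=\emptyset$. So the convergence is smooth, and $A_\infty\in\cS$ by \eqref{signslimit}.
\end{proof}

\begin{pro}\label{p:flow}
Let $B$ be an invariant connection of charge one with $\YM(B)<3$. Then there is an invariant Yang--Mills connection $A_\infty$ such that one of the following holds:
\begin{enumerate}
\item[(a)] $A_\infty$ has charge one, and $\YM(A_\infty)\le\YM(B)$;
\item[(b)] $A_\infty$ has charge zero, $\YM(A_\infty)\le\YM(B)-1$, and $S(A_\infty)=S(B)\sd\{q\}$ for some $q\in\cP$.
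\end{enumerate}
\end{pro}

\begin{proof}
Apply (R4) to an invariant flow starting at $B$. By \eqref{func} and \eqref{fatou},
$$
\|F_{A_\infty}^+\|_2^2<8\pi^2,\qquad\|F_{A_\infty}^-\|_2^2<16\pi^2,\qquad\#Z\le2 .
$$
So the charge of $A_\infty$ is $0$ or $1$. If it is $1$, we have (a). If it is $0$, then $S(A_\infty)\sd S(B)$ has odd cardinality, by Lemma \ref{l:signs}. This set is contained in $Z$, so it consists of one point. In particular $Z\ne\emptyset$, and (b) follows from \eqref{fatou}.
\end{proof}

\section{Expansion of the functional near a bubble with residual mass}

In this section we prove an equivariant form of the estimate of Taubes \cite{T1}. The background solution need not be non-degenerate.

\begin{pro}\label{p:glue}
Let $A$ be an invariant solution of $(\mathcal{Y}_0)$, and let $p\in\cP$ satisfy $F_A^+(p)\ne0$. Then there is an invariant connection $B$ of charge one with
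$$
S(B)=S(A)\sd\{p\}\qquad\mbox{and}\qquad\YM(B)<\YM(A)+1 .
$$
\end{pro}

\begin{proof}
Let $z=x-p$. Fix $r>0$ such that $B_{3r}(p)$ is embedded and contains no other point of $\cP$. Constants in this proof may depend on $A$ and $r$. In a radial gauge at $p$, the connection form $a$ of $A$ satisfies $|a|\le C|z|$ and is invariant under $z\mapsto-z$.

Let $\chi$ be a smooth cutoff function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write $\chi_t(z)=\chi(|z|/t)$. For $\delta<r/2$, set
$$
b:=\chi_rI_\delta,\qquad B_\delta:=(1-\chi_\delta)\,a+b\quad\mbox{on } B_{2r}(p)\setminus\{p\},
$$
and let $B_\delta=A$ elsewhere.

Near $p$ we have $B_\delta=I_\delta$. By Lemma \ref{l:bpst}, this form becomes smooth after a gauge transformation $g$ with $g(-z)=-g(z)$. Hence $B_\delta$ is a smooth connection on a new bundle. It is invariant, because $I_\delta$ is invariant under $z\mapsto -z$. Since $g$ is odd, $S(B_\delta)=S(A)\sd\{p\}$. The transition function is that of the instanton of charge one, so $B_\delta$ has charge one.

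On $T\setminus\{p\}$ we write
$$
F_{B_\delta}^+=F_A^++\varphi+\varphi_0,\qquad\varphi:=(d_Ab+b\wedge b)^+=(db+b\wedge b)^++[a\wedge b]^+ ,
$$
where $\varphi_0$ collects the terms containing $\chi_\delta$. Both $|a||\nabla\chi_\delta|$ and $|a||b|$ are bounded. So $\varphi_0$ is bounded and supported in $|z|\le2\delta$.

The form $(db+b\wedge b)^+$ vanishes for $|z|\le r$ and is $O(\delta^2)$ elsewhere. Therefore $|\varphi|\le C\delta^2/(\delta^2+|z|^2)$, and
\begin{equation}\label{quad}
\|\varphi\|_2^2+\|\varphi_0\|_2^2+\|\varphi_0\|_1\le C\delta^4|\ln\delta| .
\end{equation}

It remains to estimate the term which is linear in $\varphi$. We have $d_A^*F_A^+=0$ and $|b|\le C/|z|$. An integration by parts, in which the boundary term at $p$ vanishes, gives $\int\langle F_A^+,d_Ab\rangle=0$. Next, $F_A^+(z)=F_A^+(p)+O(|z|)$. So Lemma \ref{l:bpst} yields
\begin{equation}\label{lin}
\int\langle F_A^+,b\wedge b\rangle=\pi^2\delta^2\langle F_A^+(p),\Omega\rangle+O(\delta^3).
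\end{equation}
Combining \eqref{func}, \eqref{quad} and \eqref{lin}, we obtain
\begin{equation}\label{expansion}
\YM(B_\delta)=\YM(A)+1+\tfrac12\,\delta^2\langle F_A^+(p),\Omega\rangle+O(\delta^3).
\end{equation}

The radial gauge can be changed by any constant $h\in\SU(2)$. The function $h\mapsto\langle hF_A^+(p)h^{-1},\Omega\rangle$ has mean zero. It does not vanish identically, because rotations span the space of $3\times3$ matrices and $F_A^+(p)\ne0$. We choose the gauge so that it is negative, and take $B=B_\delta$ with $\delta$ small.
\end{proof}

\section{Asymptotic behavior of low energy solutions on elongated tori}

The purpose of this section is to verify the hypothesis of Proposition \ref{p:glue}.

\begin{pro}\label{p:nonzero}
There is an absolute constant $C_0$ with the following property. If $\ell_4\ge C_0\ell_2$, and $A\in\cS$ satisfies $\YM(A)\le\gamma(T)$, then $F_A^+(p)\ne0$ for every $p\in\cP$.
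\end{pro}

The statement is scale invariant, so we normalize $\ell_2=1$. We write $F=F_A$, and we also regard $A$ as a periodic connection on $\R^4$. By Minkowski's reduction theory, $\Lambda$ has a basis $v_1,\dots,v_4$ such that
\begin{equation}\label{reduced}
C^{-1}\sum x_i^2\ell_i^2\le\Big|\sum x_iv_i\Big|^2\le C\sum x_i^2\ell_i^2\qquad\mbox{for all } x\in\R^4,
\end{equation}
with $C$ absolute. All estimates below are uniform in $\ell_1\in(0,1]$.

We begin with a rigidity lemma, which does not use the involution.

\begin{lem}\label{l:rigid}
There is an absolute constant $c_0>0$ with the following property. Let $A$ be a Yang--Mills connection on $T$, and let $v\in\Lambda$ and $\theta\in\{\pm1\}$. If
$$
|v|^2\|F\|_\infty\le c_0\qquad\mbox{and}\qquad\|H_v-\theta\|_\infty\le c_0,
$$
then $\iota_vF\equiv0$.
\end{lem}

\begin{proof}
Put $\alpha=\iota_vF$. Since $v$ is constant, the Yang--Mills equation gives $d_A^*\alpha=0$. On a flat manifold the Weitzenb\"ock formula reads
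$$
\sum_k\nabla_k\nabla_kF_{ij}=-2\sum_k[F_{ik},F_{kj}].
$$
Contracting with $v$, we get $|\nabla^*\nabla\alpha|\le C|F||\alpha|$. Hence
\begin{equation}\label{boch}
\|\nabla\alpha\|_2^2\le C\|F\|_\infty\|\alpha\|_2^2 .
\end{equation}

Let $P_s$ be the parallel transport from $x$ to $x+sv$. The variation formula for holonomy is
\begin{equation}\label{varhol}
\nabla H_v=\pm H_v\,\bar\alpha,\qquad\bar\alpha_x:=\int_0^1P_s^{-1}\alpha_{x+sv}P_s\,ds,
\end{equation}
with a sign that depends only on conventions. Translations preserve the volume. So $\|\bar\alpha\|_2\le\|\alpha\|_2$, and by \eqref{boch},
$$
\|\bar\alpha-\alpha\|_2\le|v|\,\|\nabla\alpha\|_2\le C\sqrt{c_0}\,\|\alpha\|_2 .
$$

Let $\zeta$ be the traceless part of $\theta H_v$, which is a section of $\su(E)$. By \eqref{varhol} and the assumption on $H_v$, we have $|d_A\zeta\mp\bar\alpha|\le Cc_0|\bar\alpha|$. Therefore
$$
0=\Big|\int_T\langle\zeta,d_A^*\alpha\rangle\Big|=\Big|\int_T\langle d_A\zeta,\alpha\rangle\Big|\ge(1-C\sqrt{c_0})\,\|\alpha\|_2^2 .
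$$
For $c_0$ small, this forces $\alpha=0$.
\end{proof}

We first treat tori with two long directions.

\begin{lem}\label{l:two}
There is an absolute constant $K\geq 1$ such that the conclusion of Proposition \ref{p:nonzero} holds whenever $\ell_3\ge K$.
\end{lem}

\begin{proof}
Let $T\to T'$ be the quotient by the subtorus spanned by $v_1$ and $v_2$. By \eqref{reduced}, the fibres have bounded diameter. The flat two-torus $T'$ has area $\beta\ge C^{-1}\ell_3\ell_4$, diameter at most $C\ell_4$, and injectivity radius at least $C^{-1}\ell_3$.

Let $e(y)$ be the mean value of $|F|^2$ on the fibre over $y\in T'$. Taking for $\xi,\eta$ in \eqref{gamma} a basis of the dual lattice of $T'$, we get $\gamma(T)\le\Vol(T)/\beta^2$. Hence
\begin{equation}\label{e2}
\int_{T'}e\le8\pi^2/\beta .
\end{equation}

Let $x\in\R^4$ lie over $y$. A unit disc in a fibre plane is covered by fundamental domains of bounded total area. So $\int_{B_1(x)}|F|^2\le C\int_{B_1(y)}e$. For $K$ large, (R1) then gives
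\begin{equation}\label{pt2}
|F(x)|\le C\Big(\int_{B_1(y)}e\Big)^{1/2}\le C\beta^{-1/2}.
\end{equation}

Let $v\in\{v_1,v_2\}$. By Lemma \ref{l:signs}, $H_v(0)=\theta\in\{\pm1\}$. Join $0$ to a given $x\in T$ by the horizontal lift of a minimizing unit speed geodesic $c:[0,D]\to T'$, followed by a shortest segment in the fibre. A minimizing geodesic spends time at most $2$ in any unit ball. So \eqref{varhol}, \eqref{e2} and \eqref{pt2} give
$$
|H_v(x)-\theta|\le C\int_0^D\Big(\int_{B_1(c(s))}e\Big)^{1/2}ds+C\beta^{-1/2}
\le C\Big(\frac{\ell_4}{\beta}\Big)^{1/2}\le C\ell_3^{-1/2}.
$$

For $K$ large, Lemma \ref{l:rigid} shows that $\iota_{v_1}F=\iota_{v_2}F=0$. Thus $F=f\,dy_1\wedge dy_2$, in orthonormal coordinates on $T'$. The Yang--Mills equation says that $f$ is parallel in the horizontal directions. The Bianchi identity says that it is parallel along the fibres. So $|F^+|=|f|/\sqrt2$ is constant. This constant is not zero, because $A$ is not flat.
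\end{proof}

With only one long direction, the holonomy moves from one central element to the other, and Lemma \ref{l:rigid} no longer applies. We use instead a sharp lower bound for the energy of this motion.

\begin{lem}\label{l:one}
For every $K\ge1$ there is $K'$ such that the conclusion of Proposition \ref{p:nonzero} holds whenever $\ell_3\le K$ and $\ell_4\ge K'$.
\end{lem}

\begin{proof}
Constants may now depend on $K$. The symbol $o(\cdot)$ refers to $\ell_4\to\infty$, uniformly in $T$ and $A$.

Let $\Gamma=\Z v_1+\Z v_2+\Z v_3$ and let $V$ be its linear span. Let $t$ be the Euclidean coordinate normal to $V$, oriented so that $L:=t(v_4)>0$. By \eqref{reduced}, $L$ is comparable to $\ell_4$, and the slices $Y_t\cong V/\Gamma$ have bounded diameter. Write
$$
F=dt\wedge\mathsf E+\mathsf B,
$$
with $\mathsf E$ and $\mathsf B$ tangential to the slices. Let $e_{\mathsf E}(t)$ and $e_{\mathsf B}(t)$ be the mean values of $|\mathsf E|^2$ and $|\mathsf B|^2$ on $Y_t$.

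Let $\xi$ be a shortest non-zero vector of $\Gamma^*$, so that $C^{-1}\le|\xi|\le C$. The form $dt/L$ belongs to $\Lambda^*$, and $\xi$ extends to an element of $\Lambda^*$. Hence $\gamma(T)\le\Vol(T)|\xi|^2/L^2$, and
\begin{equation}\label{upper}
\int_0^L(e_{\mathsf E}+e_{\mathsf B})\,dt\le\frac{8\pi^2|\xi|^2}{L}.
\end{equation}
Covering by fundamental domains of $\Gamma$, we also have
\begin{equation}\label{ball}
\int_{B_r(x)}|F|^2\le Cr^3\int_{t(x)-r}^{t(x)+r}(e_{\mathsf E}+e_{\mathsf B})\,dt\qquad\mbox{for } x\in\R^4,\ r\ge1 .
\end{equation}
Taking $r=1$ and using (R1), we obtain $\|F\|_\infty=o(1)$.

\medskip\noindent\emph{Step 1: the two invariant slices.}
Let $p_0=0$ and $p_1=v_4/2$. For $v\in\Gamma$ put $\theta_i(v)=H_v(p_i)$. By Lemma \ref{l:signs}, $\theta_i(v)=\pm1$, and it depends only on $v$ modulo $2\Gamma$. Each class modulo $2\Gamma$ has a representative of bounded length. By Lemma \ref{l:hol}~i), it follows that $\theta_i(v)\theta_i(w)\theta_i(v+w)=1+o(1)$. So $\theta_0$ and $\theta_1$ are homomorphisms when $L$ is large.

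We have $(-1)^{\e(p_i+v/2)}=(-1)^{\e(p_i)}\theta_i(v)$. If $\theta_0=\theta_1$, then $\e$ is affine, contrary to $A\in\cS$. Hence $\theta:=\theta_0\theta_1$ is a non-trivial character of $\Gamma$.

\medskip\noindent\emph{Step 2: a sharp lower bound.}
Lemma \ref{l:frame} provides frames $u_i$ over the hyperplanes $p_i+V$ with
$$
u_i(x+v)=\theta_i(v)u_i(x),\qquad\|\nabla u_i\|_\infty=o(1).
$$
Extend $u_0$ by parallel transport in the direction of $t$. In this frame the connection is a family of $\Gamma$-periodic one-forms $a(t)$ on $V$, with $\partial_ta=\mathsf E$ and $a(0)=o(1)$.

At $t=L/2$ write $u_0=u_1g$, where $g:V\to\SU(2)$. Then
$$
g(x+v)=\theta(v)g(x),\qquad a(L/2)=g^{-1}dg+o(1).
$$
The entries of $g$ are Fourier series in $e^{2\pi i\kappa\cdot x}$. Since $\theta$ is non-trivial, all their frequencies satisfy $2\kappa\in\Gamma^*\setminus\{0\}$, and so $|\kappa|\ge|\xi|/2$. As $|g|^2=2$, the mean value of $|g^{-1}dg|^2=|dg|^2$ is at least $2\pi^2|\xi|^2$. The Cauchy--Schwarz inequality now gives
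$$
\int_0^{L/2}e_{\mathsf E}\,dt\ge\frac2L\big(2\pi^2|\xi|^2-o(1)\big).
$$
By invariance, the same bound holds on $[L/2,L]$. Comparing with \eqref{upper}, we conclude that
\begin{equation}\label{split}
\int_0^Le_{\mathsf E}\,dt=\frac{8\pi^2|\xi|^2+o(1)}{L},\qquad\int_0^Le_{\mathsf B}\,dt=o\Big(\frac1L\Big).
\end{equation}

\medskip\noindent\emph{Step 3: a balancing condition.}
The stress-energy tensor $\sum_k\langle F_{ik},F_{jk}\rangle-\frac12|F|^2\delta_{ij}$ of a solution is divergence free. Its $tt$-component is $\frac12(|\mathsf E|^2-|\mathsf B|^2)$. So $e_{\mathsf E}-e_{\mathsf B}$ does not depend on $t$, and by \eqref{split},
\begin{equation}\label{ham}
e_{\mathsf E}(t)-e_{\mathsf B}(t)\equiv\frac{8\pi^2|\xi|^2+o(1)}{L^2}.
\end{equation}
We now use \eqref{ball} with $r=L^{1/3}$. By \eqref{split} and \eqref{ham},
$$
\int_{B_r(x)}|F|^2\le CL\Big(\frac{r}{L^2}+o\Big(\frac1L\Big)\Big)=o(1).
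$$
Thus (R1) yields
\begin{equation}\label{improved}
\|F\|_\infty=o(L^{-2/3}),\qquad\|\nabla F\|_\infty=o(L^{-1}).
\end{equation}

\medskip\noindent\emph{Step 4: the curvature at a half-period.}
Let $p\in\cP$. By \eqref{improved}, $|\mathsf E|$ varies by $o(1/L)$ on the slice through $p$. So \eqref{ham} gives
$$
|\mathsf E(p)|\ge\frac{2\sqrt2\,\pi|\xi|-o(1)}{L}.
$$

For $v,w\in\Gamma$, the holonomy around the parallelogram at $p$ with sides $v$ and $w$ is the commutator of $H_v(p)$ and $H_w(p)$. It equals $1$, since both are central. If $v$ and $w$ have bounded length, Lemma \ref{l:hol}~ii) and \eqref{improved} give $F_p(v,w)=o(1/L)$.

We apply this to the vectors $\lceil1/\ell_1\rceil v_1$, $v_2$ and $v_3$. By \eqref{reduced} they have bounded length, and they span a volume which is bounded from below. Hence $|\mathsf B(p)|=o(1/L)$. For $L$ large it follows that
$$
\sqrt2\,|F^+(p)|\ge|\mathsf E(p)|-|\mathsf B(p)|>0 .\qedhere
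$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nonzero}]
Take $K$ from Lemma \ref{l:two}, and let $C_0$ be the corresponding constant $K'$ of Lemma \ref{l:one}. The first lemma applies if $\ell_3\ge K$, and the second applies otherwise.
\end{proof}

\section{Construction of solutions of charge one}

By Proposition \ref{p:least}, there is a connection $A_0$ of least energy in $\cS$, and $\YM(A_0)\le\gamma(T)$. We call $p\in\cP$ \emph{admissible} if
$$
S(A_0)\sd\{p\}\sd\{q\}\quad\mbox{is not affine for any } q\in\cP .
$$
The set $S(A_0)$ is not affine. By \eqref{dist8}, at most one affine set differs from it in exactly two points. Only these two points can fail to be admissible. So \emph{at least fourteen points are admissible}.

\begin{pro}\label{p:exist}
Suppose that $F_{A_0}^+(p)\ne0$ at some admissible point $p$. Then $(\mathcal{Y}_1)$ has an irreducible solution $A$ which is not an instanton, and $1<\YM(A)<1+\gamma(T)$.
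\end{pro}

\begin{proof}
Proposition \ref{p:glue} gives an invariant connection $B$ of charge one with
$$
S(B)=S(A_0)\sd\{p\},\qquad\YM(B)<\YM(A_0)+1\le1+\gamma(T)\le5/2 .
$$
Apply Proposition \ref{p:flow} to $B$. In case (b), the set $S(A_\infty)=S(A_0)\sd\{p\}\sd\{q\}$ is not affine, so $A_\infty\in\cS$. But then
$$
\YM(A_\infty)\le\YM(B)-1<\YM(A_0),
$$
which contradicts the choice of $A_0$. Hence case (a) occurs. So $A:=A_\infty$ solves $(\mathcal{Y}_1)$, and $\YM(A)<1+\gamma(T)$.

By \cite{BvB}, $A$ is not an instanton, and therefore $\YM(A)>1$. If $A$ were reducible, the bundle would split as $\mathcal L\oplus\mathcal L^{-1}$. Its charge $-c_1(\mathcal L)^2$ would then be even, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{p:nonzero}, $F_{A_0}^+$ vanishes at no point of $\cP$. Proposition \ref{p:exist} then gives the result for $(\mathcal{Y}_1)$. Neither the hypothesis nor $\gamma(T)$ depends on the orientation. Reversing the orientation gives the result for $(\mathcal{Y}_{-1})$.
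\end{proof}

\begin{proof}[Proof of Theorem \ref{th:alt}]
Suppose that i) fails. By Proposition \ref{p:exist}, $F_{A_0}^+$ vanishes at all admissible points, hence at fourteen or more points of $\cP$.

It remains to show that $A_0$ is irreducible. If it were reducible, its curvature would be given by a harmonic two-form on a flat torus, and so it would be parallel. This would imply $F_{A_0}^+\equiv0$. By \eqref{func}, $A_0$ would then be flat, which is impossible for an element of $\cS$.
\end{proof}

\section{Appendix}

We prove here three elementary facts used above.

\begin{lem}\label{l:bpst}
The connection $I_\delta$ in \eqref{bubble} is anti-self-dual. It extends smoothly over the origin after the gauge transformation $g(z)=(z_0+\sum z_ae_a)/|z|$. For fixed $r>0$,
$$
\int_{\R^4}(I_\delta\wedge I_\delta)^+dz=\pi^2\delta^2\,\Omega,\qquad
\int_{\R^4}|z|\,|I_\delta|^2dz\le C\delta^3,\qquad\int_{|z|>r}|I_\delta|^2dz\le C\delta^4 .
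$$
\end{lem}

\begin{proof}
Put $\rho=|z|$, $\vartheta=-\iota_z\Omega=\rho^2g\,d(g^{-1})$ and $f=\delta^2\rho^{-2}(\delta^2+\rho^2)^{-1}$, so that $I_\delta=f\vartheta$. Then
$$
g^{-1}I_\delta g+g^{-1}dg=\frac{\rho^2\,g^{-1}dg}{\delta^2+\rho^2}.
$$
This form is smooth, because its numerator is polynomial. Next,
$$
d\vartheta=-2\Omega,\qquad(d\rho\wedge\vartheta)^+=-\tfrac12\rho\,\Omega,\qquad(\vartheta\wedge\vartheta)^+=\rho^2\,\Omega .
$$
The last two identities are immediate at $z=(\rho,0,0,0)$. They hold everywhere, since the rotations which fix every $\omega_a$ act transitively on spheres.

Hence $F_{I_\delta}^+=(-\frac12\rho f'-2f+\rho^2f^2)\,\Omega=0$. Finally,
$$
\int_{\R^4}f^2\rho^2\,dz=2\pi^2\int_0^\infty\frac{\delta^4\rho\,d\rho}{(\delta^2+\rho^2)^2}=\pi^2\delta^2 .
$$
The two inequalities follow from $|I_\delta|\le Cf\rho$.
\end{proof}

\begin{lem}\label{l:hol}
Let $A$ be a connection on $\R^n$, let $p\in\R^n$, and let $|v|,|w|\le R$. The following hold, with constants depending only on $R$ and $n$.
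\begin{enumerate}
\item[i)] The holonomy around the triangle with vertices $p$, $p+v$, $p+v+w$ is $1+O(\|F\|_\infty)$.
\item[ii)] The holonomy around the parallelogram at $p$ with sides $v$ and $w$ is
$$
1-F_p(v,w)+O\big(\|\nabla F\|_\infty+\|F\|_\infty^2\big).
$$
\end{enumerate}
\end{lem}

\begin{proof}
In the radial gauge at $p$, the connection form is $a_z=\int_0^1s\,\iota_zF_{p+sz}\,ds$. For $|z|\le2R$ this gives
$$
a_z=O(\|F\|_\infty),\qquad a_z=\tfrac12\iota_zF_p+O(\|\nabla F\|_\infty).
$$
The holonomy of a loop of bounded length is $1-\oint a+O(\sup|a|^2)$. Both claims follow.
\end{proof}

\begin{lem}\label{l:frame}
Let $\Gamma$ be a lattice in $\R^3$ with a fundamental domain $D\subset B_R(0)$, and let $\theta:\Gamma\to\{\pm1\}$ be a homomorphism. Let $A$ be an $\SU(2)$ connection on $\R^3/\Gamma$ with $H_v(0)=\theta(v)$ for all $v\in\Gamma$. If $\|F\|_\infty$ is small in terms of $R$, then the pull-back of the bundle to $\R^3$ has a smooth $\SU(2)$-frame $u$ such that
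$$
u(x+v)=\theta(v)u(x),\qquad\|\nabla u\|_\infty\le C(R)\|F\|_\infty .
$$
\end{lem}

\begin{proof}
Let $s_0$ be a unit section which is parallel along the rays from $0$. For $v\in\Gamma$ put $s_v(x)=\theta(v)s_0(x-v)$. Then $s_v$ is parallel along the rays from $v$. By the assumption on the holonomy, $s_v(w)=s_w(w)$ for all $v,w\in\Gamma$. So Lemma \ref{l:hol} and its proof give
$$
|s_v(x)-s_w(x)|+|\nabla s_v(x)|\le C(R)\|F\|_\infty\qquad\mbox{if } |x-v|,\,|x-w|\le R+1 .
$$

Let $\psi$ be the convolution of the indicator function of $D$ with a fixed mollifier supported in the unit ball. Then $\sum_v\psi(x-v)=1$ and $\sum_v|\nabla\psi(x-v)|\le C$, with $C$ independent of $\Gamma$. The section $s=\sum_v\psi(\cdot-v)s_v$ therefore satisfies
$$
s(x+v)=\theta(v)s(x),\qquad\big||s|-1\big|+|\nabla s|\le C(R)\|F\|_\infty .
$$
We take for $u$ the unique $\SU(2)$-frame whose first vector is $s/|s|$.
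\end{proof}

\end{document}
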